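\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\cF{{\mathcal F}}
\def\cE{{\mathcal E}}
\newcommand{\din}{\partial^{\, in}}
\newcommand{\dout}{\partial^{\, out}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{The fluctuations of the travel time\\
in critical first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first passage percolation on $\Z^d$, $d\geq 2$, when the edges of
weight zero have the critical density. Assuming only a finite second moment,
we prove that the travel time from $0$ to $x$ has a variance $O(\ln|x|)$, and
that it either obeys a law of large numbers or converges in law. The main step
holds on any graph: the variance of a travel time is at most a constant times
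its mean.
\end{abstract}

\section{Introduction}
The edges of $\Z^d$ carry independent nonnegative weights with a common
distribution function $F$. The travel time $T(x,y)$ is the infimum of the
weights of the paths from $x$ to $y$. The model is called critical when $F(0)$
is equal to the critical probability $p_c$ of bond percolation. The time
constant is then zero \cite{K86}, and the subadditive ergodic theorem gives
no information on the fluctuations of $T$. In the plane, these fluctuations
were described by Kesten and Zhang \cite{KZ} and by Damron, Lam and Wang
\cite{DLW}. Their proofs use circuits, and the extension of the planar theory
to $d\geq 3$ is a known open problem (see the introduction of \cite{BDH}).
To our knowledge, it was not known whether the travel time satisfies a law of
large numbers, under any normalization. Our main result settles this question
in every dimension. We set $\Lambda(n)=[-n,n]^d\cap\Z^d$, we denote by
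$\rho_n$ the travel time from $0$ to the boundary of $\Lambda(n)$, and by
$\rho$ the increasing limit of $\rho_n$. The probability that $\rho$ is finite
is $0$ or $1$.

\begin{theorem}\label{main}
Let $d\geq 2$. Suppose that $F(0)=p_c$ and that the weights have a finite
second moment.

\noindent
(i) There exist constants $\kappa,\kappa'$, depending on $d$ and $F$, such that
$$\forall x\in\Z^d\quad |x|\geq 2\qquad
\Var T(0,x)\,\leq\,\kappa\,E\big(T(0,x)\big)\,\leq\,\kappa'\ln|x|\,.$$
(ii) If $\rho=\infty$ almost surely, then
$$\lim_{|x|\to\infty}\frac{T(0,x)}{E(T(0,x))}=1\quad\text{in }L^2\,,\qquad
\lim_{n\to\infty}\frac{\rho_n}{E(\rho_n)}=1\quad\text{almost surely}\,.$$
(iii) If $\rho<\infty$ almost surely, then $T(0,x)$ converges in law, as
$|x|\to\infty$, to the sum of two independent copies of $\rho$.
\end{theorem}

\noindent
The order $\ln|x|$ is attained in the plane \cite{KZ}. Both cases (ii) and
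(iii) occur there \cite{ZH,DLW}, and the analogue of (iii) for the
configuration model is proved in \cite{BDH}. For weights equal to $0$ or $1$,
case (ii) holds if and only if there is no infinite cluster at $p_c$. This has
recently been established in all dimensions (see \cite{KN,LE,OA}), but our
proofs do not use it. We obtain neither a central limit theorem nor a lower
bound on the variance.

The first inequality in (i) owes nothing to the lattice or to the value
of $F(0)$. In the next two theorems, $G$ is any countable connected graph,
$A,B$ are two nonempty sets of vertices, and $T=T(A,B)$.

\begin{theorem}\label{var}
Suppose that the weights are independent copies of a nonnegative square
integrable variable $t$. For any $w>0$ such that $P(t>w)>0$,
$$\Var T\,\leq\,\frac{2}{w}\,E\big(t^2\,|\,t>w\big)\,E(T)\,.$$
\end{theorem}

\begin{theorem}\label{exp}
Suppose that the weights are independent, with arbitrary laws on $[0,1]$. Then
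$$\forall\lambda<1\qquad
E\big(e^{\lambda T}\big)\,\leq\,\exp\Big(\frac{\lambda}{1-\lambda}E(T)\Big)\,,$$
$$\forall r>0\qquad
P\Big(\big|\sqrt{T}-\sqrt{E(T)}\big|\geq r\Big)\,\leq\,2e^{-r^2}\,.$$
If the weights take their values in $\{0,1\}$, then $\Var T\leq E(T)$ and
$$\forall\lambda\in\R\qquad
E\big(e^{\lambda T}\big)\,\leq\,\exp\big((e^\lambda-1)E(T)\big)\,.$$
\end{theorem}

\noindent
The last bound is the Laplace transform of the Poisson law of mean $E(T)$. It
is optimal, as one sees on a long line of edges which rarely have weight one.

When $F(0)<p_c$, Kesten \cite{K93} proved that $\Var T(0,x)=O(|x|)$, and
Talagrand \cite{TA} proved Gaussian concentration on this scale. In that
regime, the variance bound has been improved by a logarithmic factor
\cite{BKS,DHS}, which we do not recover. These arguments control the
fluctuations by the number of edges of an optimal path. At criticality this
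number is at least $|x|$, and it is far larger than the travel time itself.
For $d\geq 3$, the best earlier estimate we know of in the critical case is
that of Chayes \cite{CH}: the travel time grows more slowly than any power.
Kesten \cite{K93} remarked that the argument yields $\exp(C\sqrt{\ln|x|})$.
On general graphs, the closest result is due to Aldous \cite{AL}, who bounds
the variance by a multiple of the mean for exponential weights. He uses the
lack of memory of these weights, together with the monotonicity of the function
$h$ of section~\ref{explo}.

Our starting point is lemma~3.1 of Cerf \cite{CE}. There, the region reached
from a point is grown shell after shell. Whatever has been discovered so far,
one more unit of time is enough to step over it, and the configuration beyond
is untouched. This yields a geometric tail for the exit time when
$\theta(p)>0$. We use the same observation after each single edge, instead of
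after each shell. It shows that the conditional mean of $T$ stays close to the
elapsed time plus a quantity which is nonincreasing and known one step in
advance. A martingale confined in this way has small fluctuations, and no
hypothesis on $\theta(p)$ is required. As in \cite{CE}, the FKG inequality and
the symmetries of the lattice serve to aim at a prescribed point. Part (iii)
of theorem~\ref{main} rests on a variant of the counting argument of Burton
and Keane \cite{BK}.

\section{Basic notation}
The weight of an edge $e$ is denoted by $t(e)$, and the weight of a path is the
sum of the weights of its edges. For two sets of vertices $A,B$, the travel
time $T(A,B)$ is the infimum of the weights of the paths from $A$ to $B$.
In $\Z^d$, we write $\din\Lambda(n)$ for the set of the vertices of
$\Lambda(n)$ having a neighbour outside $\Lambda(n)$, and $\dout\Lambda(n)$ for
the set of these outside neighbours. A ray is an infinite self-avoiding path.
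For $x\in\Z^d$, we set
$$\rho_n(x)\,=\,T\big(x,x+\din\Lambda(n)\big)\,,\qquad
\rho(x)\,=\,\lim_{n\to\infty}\rho_n(x)\,,$$
so that $\rho_n=\rho_n(0)$ and $\rho=\rho(0)$. The variable $\rho_n(x)$ depends
only on the edges inside $x+\Lambda(n)$. By a diagonal extraction, $\rho(x)$
is the minimal weight of a ray starting from $x$. Its finiteness is therefore
a tail event, which does not depend on $x$.

It is enough to prove theorems~\ref{var} and~\ref{exp} for finite graphs.
Indeed, let us exhaust $G$ by an increasing sequence of finite connected
subgraphs, the first of which contains a path from $A$ to $B$. The travel
times in these subgraphs decrease to $T$, and they are bounded by the weight
of this path. The means, the variances and, for bounded weights, the Laplace
transforms converge by dominated convergence. Throughout
sections~\ref{explo}, \ref{bounded} and~\ref{variance}, the graph $G$ is finite
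and connected, its vertices and its edges are ordered once and for all, and
$A,B$ are disjoint (otherwise $T=0$).

\section{Stepping over the explored region}\label{explo}
We reveal the weights one at a time, in the order of Dijkstra's algorithm.
Let $i\geq 0$ and suppose that the edges $e_1,\dots,e_i$ have been examined.
For a vertex $v$, let $d_i(v)$ be the minimal weight of a path from $A$ to $v$
which uses only these edges, with $d_i(v)=\infty$ if there is no such path.
We set
$$R_i\,=\,\big\{\,v:d_i(v)<\infty\,\big\}\,,$$
$$s_{i+1}\,=\,\min\big\{\,d_i(v):
v\in B\text{ or $v$ is an endpoint of an unexamined edge}\,\big\}\,.$$
This minimum is finite, because $G$ is connected. If it is attained at a vertex
of $B$, we stop and we set $N=i$. Otherwise, let $u_{i+1}$ be the first vertex
which attains it. We examine the first unexamined edge
$e_{i+1}=\{u_{i+1},v_{i+1}\}$ containing $u_{i+1}$. We have thus
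$$s_1=0\,,\qquad R_0=A\,,\qquad R_i\,=\,A\cup\{v_1,\dots,v_i\}\,,$$
and $N$ is at most the number of edges of $G$. The time needed to reach $B$
when the whole explored region is offered for free is
$$T_i\,=\,T(R_i,B)\,.$$
The sequence $(T_i)$ is nonincreasing, from $T_0=T$ to $T_N=0$.

\begin{lemma}\label{step}
We have $0=s_1\leq\dots\leq s_{N+1}=T$. Moreover,
\begin{align}
\forall i\in\{\,0,\dots,N\,\}\qquad &T\,\geq\,s_{i+1}+T_i\,,\label{low}\\
\forall j\in\{\,1,\dots,N\,\}\qquad &T\,\leq\,s_j+t(e_j)+T(v_j,B)\,,\label{up}
\end{align}
and any path starting from $A$ and using $e_j$ has weight at least
$s_j+t(e_j)$.
\end{lemma}
\begin{proof}
Consider a path starting from $A$ which ends in $B$, or which uses an edge
outside $\{e_1,\dots,e_i\}$. We cut it just before the first such edge, or at
its end if there is none. The initial part ends in $R_i$ and, by the definition
of $s_{i+1}$, its weight is at least $s_{i+1}$. This gives \eqref{low}, and
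also the last assertion, by taking $i=j-1$.

For $i<N$, a path realizing $s_{i+2}$ either uses $e_{i+1}$, or it is one of
the paths competing in the definition of $s_{i+1}$. In both cases
$s_{i+2}\geq s_{i+1}$. Next, $s_{N+1}$ is the weight of a path from $A$ to $B$,
hence $s_{N+1}=T$ by \eqref{low}. Finally, the vertex $u_j$ is reached from $A$
in time $s_j$, which gives \eqref{up}.
\end{proof}

Let $\cF_i$ be the $\sigma$-field generated by the first $i$ examined edges and
their weights (all the examined edges if $i>N$). Conditionally on $\cF_i$, the
unexamined weights are independent and have their original laws. For a
deterministic nonempty set $R$, we define
$$h(R)\,=\,E\big(T(R,B)\big)\,,$$
and we set $H_i=h(R_i)$ for $0\leq i\leq N$.

\begin{lemma}\label{pred}
The sequence $(H_i)$ is nonincreasing, from $H_0=E(T)$ to $H_N=0$.
On the event $\{i\leq N\}$, the time $s_{i+1}$ is $\cF_i$ measurable and
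$E(T_i\,|\,\cF_i)=H_i$. The event $\{i<N\}$ belongs to $\cF_i$, and on this
event $H_{i+1}$ is $\cF_i$ measurable.
\end{lemma}
\begin{proof}
The function $h$ is nonincreasing for the inclusion. A path from $R$ to $B$ can
be started at its last visit to $R$, so $T(R,B)$ does not depend on the edges
having both endpoints in $R$. The examined edges have both endpoints in $R_i$,
whence $E(T_i\,|\,\cF_i)=h(R_i)$. The time $s_{i+1}$, the decision to stop and
the edge $e_{i+1}$ are determined by $\cF_i$. So is the set
$R_{i+1}=R_i\cup\{v_{i+1}\}$, since $v_{i+1}$ is added whatever the value of
$t(e_{i+1})$.
\end{proof}

\section{Bounded weights}\label{bounded}
We suppose here that the weights lie in $[0,1]$, and we prove
theorem~\ref{exp}. Let $1\leq i\leq N$. The time $T_i$ is realized from a
vertex of $A$, or from a vertex $v_j$ with $j\leq i$. Using \eqref{up} in the
second case, we get
\begin{equation}\label{one}
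T\,\leq\,s_i+1+T_i\,.
\end{equation}
We introduce the two quantities
\begin{align*}
D_i\,&=\,E(T\,|\,\cF_i)-s_{i+1}-H_i\,,&&0\leq i\leq N\,,\\
D'_i\,&=\,E(T\,|\,\cF_{i+1})-s_{i+1}-H_{i+1}\,,&&0\leq i<N\,.
\end{align*}
By \eqref{low}, \eqref{one} and lemma~\ref{pred}, we have $D_i\geq 0$,
$D_0=D_N=0$ and, on $\{i<N\}$,
\begin{equation}\label{DD}
D'_i\,=\,D_{i+1}+s_{i+2}-s_{i+1}\,\leq\,1\,,\qquad
E(D'_i\,|\,\cF_i)\,=\,D_i+H_i-H_{i+1}\,.
\end{equation}

\begin{proposition}\label{super}
Let $\lambda<1$ and $a=\lambda/(1-\lambda)$. The process
$$Y_i\,=\,\exp\big(\lambda s_{i+1}+aH_i\big)\,\big(1+aD_i\big)\,,$$
stopped at $N$, is a supermartingale. If the weights take their values in
$\{0,1\}$, the same is true for any $\lambda\in\R$ with $a=e^\lambda-1$.
\end{proposition}
\begin{proof}
We work on the event $\{i<N\}$, and we set $\sigma=s_{i+2}-s_{i+1}$. We claim
that
\begin{equation}\label{wait}
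e^{\lambda\sigma}\big(1+a(D'_i-\sigma)\big)\,\leq\,1+aD'_i\,.
\end{equation}
For $a=\lambda/(1-\lambda)$, we have $\lambda-a=-\lambda a$ and
$\lambda a\geq 0$. The derivative of the left side with respect to $\sigma$
is thus
$$\lambda a\,e^{\lambda\sigma}\,(D'_i-\sigma-1)\,,$$
which is nonpositive for $\sigma\geq 0$, because $D'_i\leq 1$. For weights in
$\{0,1\}$, the number $\sigma$ is an integer. By \eqref{DD}, either $\sigma=0$
or $\sigma=D'_i=1$, and in both cases \eqref{wait} is an equality for
$a=e^\lambda-1$. It follows from \eqref{wait} that
$$Y_{i+1}\,\leq\,\exp\big(\lambda s_{i+1}+aH_{i+1}\big)\,\big(1+aD'_i\big)\,.$$
The exponential factor is $\cF_i$ measurable. Setting
$\delta=H_i-H_{i+1}\geq 0$ and using \eqref{DD}, we obtain
$$E(Y_{i+1}\,|\,\cF_i)\,\leq\,\exp\big(\lambda s_{i+1}+aH_i\big)\,
e^{-a\delta}\big(1+aD_i+a\delta\big)\,.$$
The function $\delta\mapsto e^{-a\delta}(1+aD_i+a\delta)$ has derivative
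$-a^2(D_i+\delta)e^{-a\delta}$, so it is nonincreasing on $[0,\infty)$. The
right side is therefore at most $Y_i$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{exp}]
Let $m=E(T)$. We have $Y_0=e^{am}$ and $Y_N=e^{\lambda T}$, and $N$ is a
bounded stopping time. Proposition~\ref{super} yields the two bounds on the
Laplace transform. Expanding the second one at $\lambda=0$, we get
$\Var T\leq m$. For the deviation bound, we may suppose that $m>0$. Given
$y>0$, we apply Markov's inequality with $\lambda=1-\sqrt{m/y}$, for which
$$\lambda y-\frac{\lambda m}{1-\lambda}\,=\,\big(\sqrt y-\sqrt m\big)^2\,.$$
Thus $\exp\big(-(\sqrt y-\sqrt m)^2\big)$ bounds $P(T\geq y)$ when $y>m$, and
$P(T\leq y)$ when $y<m$. Letting $y$ go to $0$, we also get
\begin{equation}\label{zero}
P(T=0)\,\leq\,e^{-E(T)}\,.
\end{equation}
The deviation bound follows.
\end{proof}

\section{The variance}\label{variance}
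We return to square integrable weights, and we prove theorem~\ref{var}. The
inequality \eqref{one} is no longer available, and we have to control its
defect on average. We set
$$I\,=\,\sum_{i=1}^N\int_{s_i}^{s_{i+1}}\big(T-s-T_i\big)\,ds\,.$$

\begin{proposition}\label{energy}
We have $\Var T\leq 2E(I)$.
\end{proposition}
\begin{proof}
The intervals $[s_i,s_{i+1}]$, $1\leq i\leq N$, tile $[0,T]$, therefore
$$T^2\,=\,2\int_0^T(T-s)\,ds\,=\,2\sum_{i=1}^N(s_{i+1}-s_i)\,T_i\,+\,2I\,.$$
By lemma~\ref{pred}, the expectation of the sum does not change when we replace
$T_i$ by $H_i$. A summation by parts gives
$$\sum_{i=1}^N(s_{i+1}-s_i)\,H_i\,=\,
H_0T-\sum_{j=1}^N(H_{j-1}-H_j)\,(T-s_j)\,.$$
The event $\{j\leq N\}$ belongs to $\cF_{j-1}$. On this event, $H_{j-1}-H_j$ is
nonnegative and $\cF_{j-1}$ measurable, and \eqref{low} implies that
$E(T-s_j\,|\,\cF_{j-1})\geq H_{j-1}$. Moreover,
$$\sum_{j=1}^N(H_{j-1}-H_j)\,H_{j-1}\,\geq\,
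\frac12\sum_{j=1}^N\big(H_{j-1}^2-H_j^2\big)\,=\,\frac12H_0^2\,.$$
Since $H_0=E(T)$, we conclude that $E(T^2)\leq 2H_0^2-H_0^2+2E(I)$.
\end{proof}

We now share the time $T$ among the edges. An index $j\in\{1,\dots,N\}$ is
called a record if $T_j<T_{j-1}$. For a record $j$, we denote by $j^+$ the next
record, with $j^+=N+1$ if there is none, and we set
$$\ell(e_j)\,=\,s_{j^+}-s_j\,.$$
For all the other edges, we set $\ell(e)=0$.

\begin{lemma}\label{share}
We have $\ell(e)\leq t(e)$ for every edge $e$, and
$$\sum_e\ell(e)\,=\,T\,,\qquad I\,\leq\,\sum_e\ell(e)\,t(e)\,.$$
\end{lemma}
\begin{proof}
As long as no record has occurred, we have $T_i=T$, hence $s_{i+1}=0$ by
\eqref{low}. Thus the intervals $[s_j,s_{j^+}]$, for $j$ a record, tile
$[0,T]$, and the numbers $\ell(e)$ add up to $T$. Let $j$ be a record and let
$j\leq i<j^+$. Then $T_i=T_j=T(v_j,B)$, and lemma~\ref{step} gives
$$s_{i+1}\,\leq\,T-T_i\,\leq\,s_j+t(e_j)\,.$$
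Taking $i=j^+-1$, we get $\ell(e_j)\leq t(e_j)$. Furthermore, the integrand
in $I$ is at most $t(e_j)$ on the interval $[s_j,s_{j^+}]$.
\end{proof}

\begin{lemma}\label{blind}
Let $e$ be an edge and let $w>0$. If the weights of the other edges are fixed,
then $\min(\ell(e),w)$ takes the same value for all $t(e)>w$.
\end{lemma}
\begin{proof}
We compare the explorations associated with two values of $t(e)$ larger
than $w$. They agree until $e$ is selected. If this never happens, then
$\ell(e)=0$ in both. Suppose that $e=e_j$. Let $X$ and $X'$ be the travel times
to $B$ from $R_{j-1}$ and from $v_j$, in the graph deprived of $e$. We have
$$T_j\,=\,\min(X,X')\,,\qquad T_{j-1}\,=\,\min\big(X,t(e)+X'\big)\,.$$
As $t(e)>0$, the index $j$ is a record if and only if $X'<X$. This condition
is the same in the two explorations, and we may suppose that it holds.

By lemma~\ref{step}, any path from $A$ which uses $e$ has weight larger than
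$s_j+w$. So, if the two explorations have examined the same edges
$e_1,\dots,e_i$, with $i\geq j$, their functions $d_i$ agree at every vertex
where one of them is at most $s_j+w$. Hence either $s_{i+1}>s_j+w$ in both, or
they find the same value $s_{i+1}$ and take the same decision. As long as they
agree, they have the same records, because $T(R_i,B)$ does not depend on $t(e)$
for $i\geq j$. It follows that $\min(s_{j^+},s_j+w)$ is the same in both.
\end{proof}

\begin{proof}[Proof of theorem~\ref{var}]
Let $K=E(t^2\,|\,t>w)/w$, so that $K\geq w$. Let $e$ be an edge. If
$t(e)\leq w$, then $\ell(e)t(e)\leq K\ell(e)$. If $t(e)>w$, then, since
$\ell(e)\leq t(e)$,
$$\ell(e)\,t(e)\,\leq\,\frac{t(e)^2}{w}\,\min\big(\ell(e),w\big)\,.$$
By lemma~\ref{blind}, the two factors on the right side are independent
conditionally on $\{t(e)>w\}$. Therefore
$$E\big(\ell(e)\,t(e)\,1_{t(e)>w}\big)\,\leq\,
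K\,E\big(\ell(e)\,1_{t(e)>w}\big)\,.$$
Summing over $e$ and using lemma~\ref{share}, we get $E(I)\leq KE(T)$. We
conclude with proposition~\ref{energy}.
\end{proof}

\section{Rays of finite weight}
We come back to the lattice $\Z^d$, with independent weights of distribution
function $F$. The next result says that two rays of finite weight can be joined
at an arbitrarily small cost.

\begin{proposition}\label{rays}
Let $d\geq 2$ and suppose that $0<F(0)<1$. Almost surely,
$$\forall x,y\in\Z^d\qquad T(x,y)\,\leq\,\rho(x)+\rho(y)\,.$$
\end{proposition}
\begin{proof}
If $F(\eta)=F(0)$ for some $\eta>0$, then a ray of finite weight ends in an
infinite cluster of edges of weight zero. There is almost surely at most one
such cluster \cite{BK}, and the result follows. We suppose now that
$F(\eta)>F(0)$ for all $\eta>0$, and we argue by contradiction. Let $x,y$ and
$\delta>0$ be such that
\begin{equation}\label{far}
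P\big(T(x,y)>\rho(x)+\rho(y)+\delta\big)\,>\,0\,.
\end{equation}
By decreasing $\delta$, we can ensure that $F(\delta)<1$. We set
$\eta'=\delta/(6d)$ and we choose $\eta\in(0,\eta')$ such that
$F(\eta)<F(\eta')$. An edge $e=\{u,v\}$ is called a bridge if
\smallskip

\noindent
$\bullet\quad$ $\eta<t(e)\leq\eta'$.
\smallskip

\noindent
$\bullet\quad$ $\rho(u)\leq\eta$ and $\rho(v)\leq\eta$.
\smallskip

\noindent
$\bullet\quad$ Every path from $u$ to $v$ which avoids $e$ has weight larger
than $\delta$.
\smallskip

We show first that some edge is a bridge with positive probability. On the
event in \eqref{far}, consider two optimal rays from $x$ and $y$. Any path
joining them has weight larger than $\delta$. For $m$ large, their portions
after the last visit to $\Lambda(m)$ have weight at most $\eta$. Hence there
exist $m$ and two distinct vertices $a,b$ of $\dout\Lambda(m)$ such that the
following event $\cE$ has positive probability: each of $a,b$ is the origin of
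a ray of weight at most $\eta$ avoiding $\Lambda(m)$, and every path from $a$
to $b$ avoiding $\Lambda(m)$ has weight larger than $\delta$.

We fix a self-avoiding path $a,z_1,\dots,z_r,b$ with $r\geq 1$ and
$z_1,\dots,z_r$ in $\Lambda(m)$, and we set $e=\{a,z_1\}$. We require that
$\eta<t(e)\leq\eta'$, that the other edges of this path have weight zero, and
that all the remaining edges with an endpoint in $\Lambda(m)$ have weight
larger than $\delta$. This event has positive probability and it is independent
of $\cE$. When both occur, we have $\rho(a)\leq\eta$ and $\rho(z_1)\leq\eta$.
A path from $z_1$ to $a$ of weight at most $\delta$ which avoids $e$ would
leave $\Lambda(m)$ for the last time through $\{z_r,b\}$, and this is
forbidden by $\cE$. So $e$ is a bridge. By translation invariance, the number
$M_n$ of bridges inside $\Lambda(n)$ satisfies $E(M_n)\geq cn^d$ for some $c>0$
and all large $n$.

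We bound next $M_n$ from above. For each bridge inside $\Lambda(n)$, we follow
a ray of weight at most $\eta$ from each of its endpoints until it meets
$\din\Lambda(n)$, and we draw a link between the two vertices so obtained. We
get a multigraph on $\din\Lambda(n)$ with $M_n$ links. Suppose that it has a
cycle of length $k\leq 2d$, loops and double links included, and let $e$ be the
bridge associated with one link of this cycle. A path of weight at most $\eta$
contains no bridge. Going round the cycle, we thus obtain a path which joins
the endpoints of $e$, which avoids $e$, and whose weight is at most
$$2k\eta+(k-1)\eta'\,\leq\,6d\eta'\,=\,\delta\,.$$
This is impossible, so the multigraph has no cycle of length at most $2d$.

We finish with the classical Moore bound. Let $L=|\din\Lambda(n)|$ and suppose
that $M_n\geq L$. If we remove one by one the vertices of degree less than
$M_n/L$, we cannot remove all the links. There remains a nonempty subgraph of
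minimal degree at least $M_n/L$. In this subgraph, the non-backtracking paths
of length $d$ issued from a given vertex have distinct ends, whence
$(M_n/L-1)^d\leq L$. In all cases,
$$M_n\,\leq\,L+L^{1+1/d}\,=\,O\big(n^{d-1/d}\big)\,,$$
which contradicts the lower bound on $E(M_n)$.
\end{proof}

\section{Completion of the proof of theorem~\ref{main}}
The first inequality in (i) is theorem~\ref{var}. For the second one, let
$T^*$ be the travel time associated with the weights $1_{t(e)>0}$, and let
$\tau(x,y)$ be the probability that $x$ and $y$ are connected in critical bond
percolation. We choose an optimal path for $T^*$ as a function of the set of
the edges of weight zero, and we condition on this set. Together with
\eqref{zero}, this gives
\begin{equation}\label{mean}
E\big(T(0,x)\big)\,\leq\,E(t\,|\,t>0)\,E\big(T^*(0,x)\big)\,\leq\,
E(t\,|\,t>0)\,\ln\frac{1}{\tau(0,x)}\,.
\end{equation}
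We bound $\tau$ from below by a standard reflection argument (see for instance
\cite{C15}). At $p_c$, for any finite set $S$ containing $0$, the sum over the
edges $\{y,z\}$ with $y\in S$, $z\notin S$ of the probability that $0$ is
connected to $y$ inside $S$ is at least $1/p_c$ \cite{DT}. We take
$S=\Lambda(n)$, $n\geq 1$. By symmetry, there exists $y$ with first coordinate
$n$ such that $\tau(0,y)\geq cn^{1-d}$, where $c>0$ depends only on $d$. Let
$z=(2n,0,\dots,0)$. The reflection which exchanges $0$ and $z$ fixes $y$, so
the FKG inequality \cite{GR} yields
$$\tau(0,z)\,\geq\,\tau(0,y)\,\tau(y,z)\,=\,\tau(0,y)^2\,\geq\,
c^2n^{2-2d}\,.$$
Any $x\in\Z^d$ is reached from $0$ by at most $d$ moves of even length along
the axes, followed by at most $d$ single edges. The second inequality in (i)
follows from \eqref{mean} and the triangle inequality.

Suppose now that $\rho=\infty$ almost surely. Then $m_n=E(\rho_n)$ tends to
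infinity. Since $T(0,x)\geq\rho_n$ for $x\notin\Lambda(n)$, the mean of
$T(0,x)$ tends to infinity with $|x|$, and the convergence in $L^2$ follows
from (i). An optimal path for $\rho_n$ can be extended by one edge leaving
$\Lambda(n)$, whose weight is independent of the edges inside $\Lambda(n)$.
Hence $m_{n+1}\leq m_n+E(t)$. Let $n_k$ be the first integer such that
$m_{n_k}\geq k^2$. We have $m_{n_k}\sim k^2$ and, by theorem~\ref{var},
$$\forall\varepsilon>0\qquad
P\big(|\rho_{n_k}-m_{n_k}|\geq\varepsilon m_{n_k}\big)\,\leq\,
\frac{\kappa}{\varepsilon^2k^2}\,.$$
By the Borel--Cantelli lemma, $\rho_{n_k}/m_{n_k}$ tends to $1$ almost surely.
The sequences $\rho_n$ and $m_n$ are nondecreasing and $m_{n_{k+1}}/m_{n_k}$
tends to $1$, so the whole sequence $\rho_n/m_n$ converges. This proves (ii).

Suppose finally that $\rho<\infty$ almost surely. For $x\notin\Lambda(2n)$, the
boxes $\Lambda(n)$ and $x+\Lambda(n)$ are disjoint, and proposition~\ref{rays}
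gives
$$\rho_n(0)+\rho_n(x)\,\leq\,T(0,x)\,\leq\,\rho(0)+\rho(x)\,.$$
The left side is the sum of two independent copies of $\rho_n$. The difference
between the two extreme terms is the sum of two variables distributed as
$\rho-\rho_n$. It tends to $0$ in probability as $n\to\infty$, uniformly
in $x$. Letting first $|x|$ and then $n$ go to infinity, we obtain (iii).

\begin{thebibliography}{99}
\bibitem{AL} D. Aldous, \emph{Weak concentration for first passage percolation
times, graph coverage and general increasing set-valued processes}, ALEA
\textbf{13} (2016).
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, \emph{First passage
percolation has sublinear distance variance}, Ann. Probab. \textbf{31} (2003).
\bibitem{BDH} S. Bhamidi, R. Durrett and X. Huang, \emph{Critical first passage
percolation on random graphs}, arXiv:2412.03415.
\bibitem{BK} R. M. Burton and M. Keane, \emph{Density and uniqueness in
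percolation}, Comm. Math. Phys. \textbf{121} (1989).
\bibitem{CE} R. Cerf, \emph{The travel time in a finite box in supercritical
Bernoulli percolation}, arXiv preprint (2013).
\bibitem{C15} R. Cerf, \emph{A lower bound on the two-arms exponent for
critical percolation on the lattice}, Ann. Probab. \textbf{43} (2015).
\bibitem{CH} L. Chayes, \emph{On the critical behavior of the first passage
time in $d\geq 3$}, Helv. Phys. Acta \textbf{64} (1991).
\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe, \emph{Sublinear variance in
first-passage percolation for general distributions}, Probab. Theory Related
Fields \textbf{163} (2015).
\bibitem{DLW} M. Damron, W.-K. Lam and X. Wang, \emph{Asymptotics for 2D
critical first passage percolation}, Ann. Probab. \textbf{45} (2017).
\bibitem{DT} H. Duminil-Copin and V. Tassion, \emph{A new proof of the
sharpness of the phase transition for Bernoulli percolation on $\Z^d$},
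arXiv:1502.03051.
\bibitem{GR} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.
\bibitem{K86} H. Kesten, \emph{Aspects of first passage percolation}, Lecture
Notes in Math. \textbf{1180}, Springer, 1986.
\bibitem{K93} H. Kesten, \emph{On the speed of convergence in first-passage
percolation}, Ann. Appl. Probab. \textbf{3} (1993).
\bibitem{KZ} H. Kesten and Y. Zhang, \emph{A central limit theorem for
``critical'' first-passage percolation in two dimensions}, Probab. Theory
Related Fields \textbf{107} (1997).
\bibitem{KN} G. Kozma and S. Nitzan, \emph{A reduction of the $\theta(p_c)=0$
problem to a conjectured inequality}, arXiv preprint (2024).
\bibitem{LE} \emph{$\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in
all dimensions $d\geq 2$, in Lean 4/Mathlib},
github.com/anthropics/formal-math (2026).
\bibitem{OA} OpenAI, \emph{No percolation at criticality on quasi-transitive
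graphs}, preprint, github.com/openai/math (2026).
\bibitem{TA} M. Talagrand, \emph{Concentration of measure and isoperimetric
inequalities in product spaces}, Publ. Math. IH\'ES \textbf{81} (1995).
\bibitem{ZH} Y. Zhang, \emph{Double behavior of critical first-passage
percolation}, in Perplexing problems in probability, Birkh\"auser, 1999.
\end{thebibliography}
\end{document}
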